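# Bounded solutions of the bistable heat equation with no stationary limit profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gallay and Slijepčević proved in 2001 that, for $N\le2$, every bounded solution of $u_t=\Delta u+f(u)$ on $\mathbb R^N$ has a steady state in its $\omega$-limit set. We show that this fails in every dimension $N\ge4$, already for the cubic bistable nonlinearity. That equation has nonstationary almost periodic solutions and infinite topological entropy, although it is formally a gradient flow. In dimension three, the same phenomena occur after an arbitrarily small, spatially decaying perturbation of $f$.

## 1. The problem and the results

Consider
$$u_t=\Delta u+f(u),\qquad x\in\mathbb R^N.\tag{1}$$
For a bounded solution, $\omega(u)$ is the set of locally uniform limits of $u(\cdot,t_n)$ as $t_n\to\infty$. On a bounded domain, the energy forces every such limit to be a steady state. On $\mathbb R^N$ the energy may be infinite, and the basic question is:

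> Does $\omega(u)$ always contain at least one steady state?

### Previous results

- For $N\le2$ the answer is yes, by Gallay and Slijepčević [5, 6]; see also the survey [10, §2.2]. They prove that bounded solutions approach the set of steady states in time average. Hence invariant measures are carried by steady states, and the topological entropy is zero.
- The set $\omega(u)$ can contain nonstationary profiles *in addition to* steady states. See Eckmann–Rougemont [3], Poláčik [9] and Poláčik–Yanagida [11].
- For $N\ge3$, there are equations $u_t=\Delta u+F(x,u)$ with time-periodic solutions [5]. Such examples are impossible for bounded solutions of (1), or for any uniformly smooth $F$ (Proposition 10 below).
- In every dimension, the entropy *per unit volume* is zero (Zelik [13]).

To my knowledge, the question for (1) was open in every dimension $N\ge3$.

### New results

We make one assumption.

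**(H)** $f\in C^\infty(\mathbb R)$, $f(0)=0$ and $f'(0)<0$. The equation $\Delta U+f(U)=0$ on $\mathbb R^3$ has a positive, radially decreasing solution tending to $0$ at infinity, and the $L^2$ kernel of $\Delta+f'(U)$ is spanned by $\partial_1U,\partial_2U,\partial_3U$.

This holds, with $U(0)<1$, for
$$f(u)=u(1-u)(u-\theta),\qquad 0<\theta<\tfrac12.\tag{2}$$
Indeed, scaling turns (2) into $-u^3+u^2-\theta(1+\theta)^{-2}u$. By [8, Theorem 2], the nonlinearity $-u^3+u^2-au$ satisfies (H) for $0<a<2/9$, and $U$ lies below its largest zero.

Let $\mathbb Z_2$ be the 2-adic integers. Put
$$\Sigma_k=\mathbb Z_2\times\{1,\dots,k\}^{\mathbb Z},\qquad \sigma\big(\nu,(s_j)\big)=\big(\nu+1,(s_{j+1})\big).$$
An *entire* solution is one defined for all $t\in\mathbb R$.

**Theorem 1.** Assume (H), and let $N\ge4$, $k\ge1$, $\varepsilon>0$. There are entire solutions $u_z$ of (1), $z\in\Sigma_k$, with $0<u_z<U(0)+\varepsilon$, such that:

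- **(a)** $u_z(x,t+1)=u_{\sigma z}(x,t)$.
- **(b)** The map $z\mapsto u_z$ is continuous into $C_{\rm loc}(\mathbb R^{N+1})$, and $z\mapsto u_z(\cdot,0)$ is injective.
- **(c)** There are $R_*,c_*>0$ with $\max_{|x|\le R_*}|\partial_tu_z(x,t)|\ge c_*$ for all $z$ and all $t$.

**Corollary 2.** Let $N\ge4$ and let $f$ be given by (2). Let $\mathscr A$ be the set of time slices of entire solutions with values in $[0,1]$, with the locally uniform topology.

1. There is a solution $0<u<1$ such that **$\omega(u)$ contains no steady state**. It can be chosen almost periodic as a map $\mathbb R\to C_{\rm loc}(\mathbb R^N)$.
2. There is an invariant probability measure on $\mathscr A$ whose support contains no steady state.
3. The time-one map on the compact set $\mathscr A$ has infinite topological entropy.

Call $F(x,u)$ *uniformly smooth* if it and all its derivatives are bounded on $\mathbb R^N\times[-M,M]$ for each $M$. The theory of [5, 6] covers such $F$ when $N\le2$. The next theorem shows that this restriction on $N$ is sharp within that class.

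**Theorem 3.** Assume (H). There is a uniformly smooth $F$ on $\mathbb R^3\times\mathbb R$ such that the conclusions of Theorem 1 hold for $u_t=\Delta u+F(x,u)$ on $\mathbb R^3$. The norm $\|F(x,\cdot)-f\|_{C^1[0,U(0)+1]}$ tends to $0$ as $|x|\to\infty$, and its supremum over $x$ can be made arbitrarily small.

I do not settle the $x$-independent equation in dimension exactly three, nor the balanced case $\theta=\frac12$.

### Method

The starting point is the method of Fusco [4], which goes back to Carr–Pego and Fusco–Hale. One superposes translates of nondegenerate heteroclinics and solves the equation modulo the translation modes. The resulting Lagrange multipliers give the velocities of the layers.

Here the heteroclinic runs in *time*, from $U$ to $0$. We place it across a large circle in $\mathbb R^4$ and absorb the multiplier into the velocity of the circle. The result is a ring that comes in from infinity by curvature and then dies at a fixed radius. We glue infinitely many rings, one dying at each integer time.

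The rings must stay apart throughout their infinite past. About $L^2$ of them have radius of order $L$, so they occupy a volume of order $L^3$ in a ball of volume of order $L^4$. We exploit this room by placing the rings over suitably ordered fibres of the Hopf fibration.

The Hopf reduction was used for elliptic concentration problems by Ruf and Srikanth [12]. Section 5 follows the inner–outer gluing principle, as in [1]. Infinite families of interacting pulses were studied by Zelik and Mielke [14].

## 2. Setting

After rescaling $x$ and $t$, assume $f'(0)=-1$. It suffices to prove Theorem 1 for $N=4$, since we can add dummy variables. We treat two cases of
$$u_t=\Lambda u+f(u),\qquad x\in\mathbb R^n,\tag{3}$$
together. Identify $\mathbb R^3$ with $\mathbb R\times\mathbb C$.

**Case I.** Here $\mathbb R^n=\mathbb C^2$, $\Lambda=\Delta$, $p=2$ and $\beta=\iota=1$. *All functions of $x$ are required to be invariant under $x\mapsto e^{i\alpha}x$.* For $x=(x_1,x_2)$ with $x_1\ne0$, put
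$$Y(x)=\big(|x_1|,\;x_2\bar x_1/|x_1|\big)\in\mathbb R^3,\qquad \mathbf b(Y)=e_1/Y_1 .$$
The fibres of $Y$ are exactly the orbits of the circle action.

**Case II.** Here $n=3$, $p=9/4$, $\iota=0$, and $\beta>0$ is arbitrary. Fix a smooth radial $\gamma_0\le0$ equal to $-4|x|^{-1/4}$ for $|x|\ge1$. Put
$$\gamma=\beta\gamma_0,\qquad \Lambda=\Delta+\nabla\gamma\cdot\nabla,\qquad Y(x)=x,\qquad \mathbf b=\nabla\gamma.$$

In both cases,
$$\Lambda(v\circ Y)=\big(\Delta v+\mathbf b\cdot\nabla v+\iota Y_1^{-2}\partial_\varphi^2v\big)\circ Y,\qquad \partial_\varphi=Y_2\partial_3-Y_3\partial_2 .\tag{4}$$
In Case I this follows by using polar coordinates for $x_1$.

On $\{Y_1\ge1\}$, the field $\mathbf b$ is homogeneous of degree $1-p$, and $\mathbf b(Re_1)=\beta R^{1-p}e_1$. Let $\Gamma=Y^{-1}(e_1)$, which is a circle in Case I and a point in Case II. Then
$$|Y(x)|=|x|,\qquad |Y(x)-Re_1|=\operatorname{dist}(x,R\Gamma).$$

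**Scales.** Let $S$ be a large parameter and $I=(-\infty,S]$. For $(y,t)\in\mathbb R^3\times I$ and $\langle y\rangle=(1+|y|^2)^{1/2}$, define
$$\tau=2S-t\ge S,\qquad r=(p\beta\tau)^{1/p},\qquad \rho=\tau^{1/25},\qquad d=\langle y\rangle+\log(1+e^t).$$
Thus $\dot r=-\beta r^{1-p}$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$\eta=\chi(d/\rho),\qquad \tilde\eta=\chi\big(d/(2\rho)\big).$$
All derivatives of these cutoffs are bounded independently of $S$.

Constants $C$ never depend on $S$, and $o(1)$ refers to $S\to\infty$. The parameter $S$ is chosen last.

**Norms.** For $l\in\{0,2\}$ and $P=(y,t)$, let $|g|_{l,P}$ be the parabolic Hölder norm $C^{l+1/2,\,l/2+1/4}$ on $B_1(y)\times(t-1,t]$. For a weight $m>0$, let $X^l(m)$ be the Banach space with norm
$$\|g\|_{l,m}=\sup_P|g|_{l,P}/m(P).$$
The subspace of $X^0(m)$ consisting of functions of $t$ alone is $X_t(m)$.

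We use interior parabolic Schauder estimates freely. For $v$ bounded in $X^0(1)$, the remainder $Q_v(w)=f(v+w)-f(v)-f'(v)w$ satisfies
$$|Q_v(w)-Q_v(w')|_{0,P}\le C\big(|w|_{0,P}+|w'|_{0,P}\big)\,|w-w'|_{0,P}\tag{5}$$
whenever $|w|_{0,P},|w'|_{0,P}\le1$.

**Tame operators.** Call a bounded linear operator $T$ between these spaces *tame* if $Th_i\to Th$ pointwise whenever $(h_i)$ is bounded and $h_i\to h$ pointwise. By Arzelà–Ascoli, differential operators of order at most two with coefficients in $X^0(1)$ are tame. Sums, products and norm limits of tame operators are tame.

In particular, suppose $A,T$ are tame and $\|AT-\mathrm{Id}\|\le\frac12$. Then the Neumann series shows that $T(AT)^{-1}$ is a tame right inverse of $A$, of norm at most $2\|T\|$.

## 3. One ring

**Lemma 4.** The equation $V_t=\Delta V+f(V)$ on $\mathbb R^3$ has an entire solution $V$ with these properties:

- $V$ is radially nonincreasing, $0<V<U$, and $V_t<0$.
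- $V\to U$ as $t\to-\infty$, uniformly with all derivatives.
- $V$ and each of its derivatives are $O(e^{-d/4})$.

*Proof.* Comparison gives $U\le Ce^{-|y|/2}$.

We first show that a steady state $Z\not\equiv U$ with $0\le Z\le U$ vanishes. The set $A=\{a\in\mathbb R^3: Z\le U(\cdot-a)\}$ is closed and contains $0$. Let $a\in A$. We cannot have $Z\equiv U(\cdot-a)$, since $Z\le U$ would then force $a=0$. So $Z<U(\cdot-a)$ by the strong maximum principle.

For $a'$ near $a$, the inequality $Z<U(\cdot-a')$ persists on a large ball. Outside that ball both functions take values where $f'<0$, so the maximum principle gives $a'\in A$. Hence $A=\mathbb R^3$, and $Z=0$.

Now take the initial datum $U(|y|+\epsilon)$. It is a weak supersolution below $U$, because $U'\le0$. The solution is radially nonincreasing and decreases in time, and its limit is $0$ by the above.

Shift time so that its value at $(0,0)$ is $U(0)/2$. As $\epsilon\to0$, the initial time tends to $-\infty$ by continuous dependence. A subsequence converges to an entire solution $V$, nonincreasing in time, with $V(0,0)=U(0)/2$.

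The limits of $V$ at $t=-\infty$ and $t=+\infty$ are steady states, so they are $U$ and $0$. The convergence is uniform because $V\le U$. The strict inequalities follow from the strong maximum principle.

Finally, $V\le Ce^{-t/2}$ for $t\ge0$ by comparison with an ODE. Together with $V\le U$ this gives $V\le Ce^{-d/4}$. Parabolic estimates give the statements about derivatives. ∎

We next solve the linearized equation modulo translations. Put
$$\mathcal A(w,\lambda)=(\partial_t-\Delta-f'(V))w+\lambda(t)\cdot\nabla V,\qquad m_K=\tau^{-K}e^{-\kappa d}.$$

**Lemma 5.** There are $\kappa\in(0,\frac18]$ and $C_0$, depending only on $f$ and $V$, with the following property. For each $K\ge1$ and all $S\ge S_0(K)$, the operator $\mathcal A$ on $\mathbb R^3\times I$ has a tame right inverse
$$\mathcal R_K:X^0(m_K)\to X^2(m_K)\times X_t(\tau^{-K})^3$$
of norm at most $C_0$. It commutes with rotations of $\mathbb R^3$.

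*Proof.* We first work on $\mathbb R^3\times\mathbb R$ with weight $1$.

*Step 1: $U$ in place of $V$.* The operator $L=\Delta+f'(U)$ is self-adjoint on $L^2$ with essential spectrum $(-\infty,-1]$. So $0$ is an isolated eigenvalue. Let $\Pi_-,\Pi_0,\Pi_+$ be the projections for the negative, zero and positive spectrum.

Given $h\in X^0(1)$, put
$$w_0(t)=\int_0^\infty e^{s(\Delta-1)}h(t-s)\,ds,\qquad g=(1+f'(U))w_0 .$$
Then $w_0\in X^2(1)$ and $g\in X^0(1)$. Moreover $t\mapsto g(t)\in L^2$ is bounded and Lipschitz. Using (H), define $\lambda$ by $\lambda\cdot\nabla U=\Pi_0g$, and put
$$w_1(t)=\int_{-\infty}^te^{(t-s)L}\Pi_-g(s)\,ds-\int_t^\infty e^{(t-s)L}\Pi_+g(s)\,ds .$$
This function is bounded in $L^2$ and solves $(\partial_t-L)w_1=g-\lambda\cdot\nabla U$. Interior estimates give $\|w_1\|_{2,1}\le C\|h\|_{0,1}$. Since $(\partial_t-L)w_0=h-g$, we obtain
$$(\partial_t-L)(w_0+w_1)+\lambda\cdot\nabla U=h.$$
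The construction is tame by dominated convergence.

*Step 2: the profile $V$.* Let $\tilde V=U+\chi(t+t_1)(V-U)$. For a fixed large $t_1$, the operator $\tilde{\mathcal A}$ formed with $\tilde V$ is a small perturbation of the one in Step 1. So it has a tame right inverse.

If $\tilde{\mathcal A}(w,\lambda)=h$, then $h'=h-\mathcal A(w,\lambda)$ vanishes for $t\le-t_1$. Solve $(\partial_t-\Delta-f'(V))w'=h'$ forward in time, with $w'=0$ for $t\le-t_1$. Since $f'(V)\le-\frac12$ for large $t$, the maximum principle and Schauder estimates give $\|w'\|_{2,1}\le C\|h\|_{0,1}$. Then $\mathcal A(w+w',\lambda)=h$. Tameness follows from uniqueness of bounded solutions of the Cauchy problem.

Extending $h$ by $h(y,\min(t,S))$, we get a right inverse on $\mathbb R^3\times I$ whose norm is bounded independently of $S$.

*Step 3: weights.* For $m=m_K$,
$$m^{-1}\mathcal A(mw,\tau^{-K}\lambda)-\mathcal A(w,\lambda)=\frac{m_t-\Delta m}{m}\,w-2\frac{\nabla m}{m}\cdot\nabla w+(e^{\kappa d}-1)\,\lambda\cdot\nabla V .$$
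Suppose $\kappa\le\frac18$ and $K\le S$. In the unweighted spaces, the right side has operator norm at most $C(\kappa+K/S)$, with $C$ independent of $\kappa$ and $K$. Multiplication by $m$ or $\tau^{-K}$ identifies unweighted and weighted spaces with uniform constants.

Choose $\kappa$ small, then $S$ large, and apply the Neumann series. Every step commutes with rotations. ∎

Let a radius $R(t)$ satisfy
$$\dot R=-\beta R^{1-p}-c(t),\qquad R(S)=r(S).\tag{6}$$
Use the moving coordinate $y=Y(x)-R(t)e_1$. By (4), wherever $\tilde\eta=1$ the operator $\partial_t-\Lambda$ becomes
$$\mathcal H=\partial_t-\Delta+c\,\partial_1-B_R,\tag{7}$$
where
$$B_R=\tilde\eta\Big[\big(\mathbf b(Re_1+y)-\mathbf b(Re_1)\big)\cdot\nabla+\iota(R+y_1)^{-2}\partial_\varphi^2\Big].$$

**Lemma 6.** For large $S$ there are $c$, $R$ and $W$ satisfying (6) and $\mathcal HW=f(W)$ on $\mathbb R^3\times I$, with
$$\|W-V\|_{2,m_1}+\|c\|_{0,1/\tau}\le C,\qquad |R-r|\le C\log\tau .$$
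The coefficients of $B_R$ have $|\cdot|_{0,P}$ norm at most
$$C\min(\langle y\rangle,\rho)^2/\tau.\tag{8}$$

*Proof.* Consider pairs $(w,c)$ in the closed ball of radius $M$ in $X^2(m_1)\times X_t(1/\tau)$, with $w$ invariant under rotations about the $e_1$-axis.

In the variable $\tau$, equation (6) reads $dR/d\tau=\beta R^{1-p}+c$, and $R^{1-p}$ is decreasing in $R$. So, as long as two solutions are positive,
$$|R[c]-R[c']|\le\int_t^S|c-c'|\le\|c-c'\|_{0,1/\tau}\log\tau .$$
Since $R[0]=r$, for large $S$ the solution exists on $I$, with $r/2\le R\le2r$ and $|\dot R|\le1$. By (6), also $|\dot R[c]-\dot R[c']|\le\|c-c'\|_{0,1/\tau}$.

On the support of $\tilde\eta$ we have $|y|\le4\rho=o(r)$. There $|D\mathbf b(Re_1+y)|\le Cr^{-p}\le C/\tau$ and $\iota R^{-2}\le C/\tau$. This gives (8), with $C$ independent of $M$.

Differentiating the coefficients in $R$ gains a factor $C/r$. Hence the coefficients of $B_{R[c]}-B_{R[c']}$ obey (8) with an extra factor $Cr^{-1}\log\tau\,\|c-c'\|_{0,1/\tau}$.

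For $W=V+w$, the equation $\mathcal HW=f(W)$ is
$$\mathcal A(w,ce_1)=\mathcal N(w,c):=B_{R[c]}(V+w)-c\,\partial_1w+Q_V(w).$$
Use (5), (8), the decay of $V$, and $\rho^2/\tau\le S^{-1/2}$. They give $\|\mathcal N\|_{0,m_1}\le C_1+o(1)$, with $C_1$ independent of $M$. They also show that $\mathcal N$ has Lipschitz constant $o(1)$.

The function $\mathcal N(w,c)$ is axially symmetric. So $\mathcal R_1\mathcal N$ consists of an axially symmetric function and a multiplier parallel to $e_1$. With $M=2C_0C_1$, the map $\mathcal R_1\mathcal N$ is a contraction of the ball for large $S$. Its fixed point proves the lemma. ∎

The full linearization at $W$ can be inverted at the cost of one power of $\tau$.

**Lemma 7.** There is $K\ge3$ such that, for large $S$, the operator $\mathcal H-f'(W)$ has a tame right inverse $\mathcal T:X^0(m_K)\to X^2(m_{K-1})$ with $\|\mathcal T\|\le C$.

*Proof.* Write $\mathcal H-f'(W)=\mathcal M_0+\mathcal M_1$, where $\mathcal M_0=\partial_t-\Delta-f'(V)$. The operator $\mathcal M_1$ contains no time derivative. By Lemma 6, its coefficients obey (8).

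Given $h$ with $\|h\|_{0,m_K}\le1$, put
$$(w,\lambda)=\mathcal R_Kh,\qquad a(t)=\int_{-\infty}^t\lambda,\qquad \mathcal T_0h=w+a\cdot\nabla V .$$
Since $\mathcal M_0\nabla V=0$, we have $\mathcal M_0\mathcal T_0h=h$. With $C$ independent of $K\ge3$,
$$|a|_{2,P}\le C(K^{-1}+S^{-1})\,\tau^{1-K}.$$
So $\mathcal T_0$ is bounded into $X^2(m_{K-1})$. It is tame by dominated convergence.

By (8) and Lemma 4, $|\mathcal M_1\nabla V|_{0,P}\le C\tau^{-1}e^{-\kappa d}$. Therefore
$$\|\mathcal M_1\mathcal T_0h\|_{0,m_K}\le C(K^{-1}+S^{-1/2}),$$
again with $C$ independent of $K$. Choose $K$, and then $S$, so that this is at most $\frac12$. Set $\mathcal T=\mathcal T_0(\mathrm{Id}+\mathcal M_1\mathcal T_0)^{-1}$. ∎

This $K$ is fixed from now on.

## 4. Packing infinitely many rings

For $\zeta\in\mathbb C$ with $|\zeta|\le1$, choose a matrix $O(\zeta)$, continuous in $\zeta$, such that
$$O(\zeta)(1,0)=(1,\zeta)/\sqrt{1+|\zeta|^2}.$$
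Take $O(\zeta)\in SU(2)$ in Case I and $O(\zeta)\in SO(3)$ in Case II. These maps preserve $\Lambda$, and in Case I they commute with the circle action.

For unit vectors $a,a'\in\mathbb C^2$ we have $|e^{i\alpha}a-a'|\ge|\det(a,a')|$. Since $\mathbb R\times\mathbb C\subset\mathbb C^2$, in both cases
$$\operatorname{dist}\big(O(\zeta)\Gamma,O(\zeta')\Gamma\big)\ge\tfrac12|\zeta-\zeta'|.\tag{9}$$

Fix $\delta>0$. Let $\Xi_\delta$ be the set of sequences $\xi=(\xi_j)_{j\in\mathbb Z}$ in the closed unit disc such that
$$|\xi_i-\xi_j|\ge\delta|i-j|^{-2/3}\qquad(i\ne j).$$
Give it the product topology and the shift $(\sigma\xi)_j=\xi_{j+1}$. All estimates below are uniform in $\xi\in\Xi_\delta$.

For $t-j\le S$, define the $j$-th chart and tube by
$$\pi_j(x,t)=\big(Y(O(\xi_j)^{-1}x)-R(t-j)e_1,\ t-j\big),\qquad \mathcal U_j=\pi_j^{-1}\{d<3\rho\}.$$
For large $S$, the condition $d<3\rho$ forces $t-j<S/2$, so $\mathcal U_j$ is open.

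**Lemma 8.** For large $S$, the tubes $\mathcal U_j$ are pairwise disjoint.

*Proof.* Let $j=i+q$ with $q\ge1$, and let $t-i\le S$. Write $\tau=\tau(t-j)$, $r_j=r(t-j)$ and $r_i=r(t-i)$. Concavity of $\tau^{1/p}$ gives $r_j-r_i\ge qr_j/(p\tau)$.

For unit vectors $a,a'$,
$$|r_ja-r_ia'|\ge\max\big(r_j-r_i,\ \tfrac12r_j|a-a'|\big).$$
By (9), the distance between $r_jO(\xi_j)\Gamma$ and $r_iO(\xi_i)\Gamma$ is therefore at least
$$r_j\max\Big(\frac q{p\tau},\ \frac\delta4q^{-2/3}\Big)\ \ge\ C^{-1}\tau^{1/p-2/5}\ \ge\ C^{-1}\tau^{2/45}.$$
For the first inequality, distinguish $q\ge\tau^{3/5}$ from $q\le\tau^{3/5}$.

At time $t$, each of the two tubes lies within distance $3\tau^{1/25}+C\log\tau$ of the corresponding set. Since $\frac1{25}<\frac2{45}$ and $\tau\ge S$, they are disjoint. ∎

## 5. Gluing

Introduce the time-independent weight
$$\mu(x)=(S^{2/p}+|x|^2)^{p/2}\ge S.$$
On $\mathcal U_j$ we have $\frac12r(t-j)\le|x|\le2r(t-j)$, so $\mu$ is comparable to $\tau(t-j)$ there. In particular, a compact set of space-time meets $\mathcal U_j$ only for $j$ in a finite set independent of $\xi$.

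For $v$ supported in $\{d\le2\rho\}$, let $v^{[j]}$ equal $v\circ\pi_j$ on $\mathcal U_j$ and $0$ elsewhere. The approximate solution is
$$u_*^\xi=\sum_{j\in\mathbb Z}(\eta W)^{[j]}.$$

**Proposition 9.** For large $S$ and each $\xi\in\Xi_\delta$, equation (3) has an entire solution $u^\xi$ with
$$\|u^\xi-u^\xi_*\|_{2,1}\le CS^{-2}.$$
The map $\xi\mapsto u^\xi$ is continuous into $C_{\rm loc}$, and $u^\xi(x,t+1)=u^{\sigma\xi}(x,t)$.

*Proof.* We record three facts.

**(F1)** By (7), $(\partial_t-\Lambda)v^{[j]}=(\mathcal Hv)^{[j]}$.

**(F2)** The charts preserve local Hölder norms up to uniform constants. Indeed, the derivatives of $Y$ of each positive order are uniformly bounded on the tubes, $Y$ is the identity on $(0,\infty)\times\mathbb C$, and $\dot R$ is bounded in $X_t(1)$. With Lemma 8 this gives
$$\Big\|\sum_jv_j^{[j]}\Big\|_{l,\mu^{-a}}\le C\sup_j\|v_j\|_{l,\tau^{-a}}\qquad(0\le a\le K).$$
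Conversely, any $\psi\in X^0(\mu^{-K})$ has the form $\psi_j\circ\pi_j$ on $\mathcal U_j$. It satisfies $|\psi_j|_{0,P}\le C\tau^{-K}\|\psi\|_{0,\mu^{-K}}$ where $d\le\frac52\rho$.

**(F3)** If $v$ is supported in $\{\rho\le d\le2\rho\}$, then
$$\|v\|_{0,\tau^{-K}}\le o(1)\,\|v\|_{0,e^{-\kappa d}}.$$
This holds because $\sup_{\tau\ge S}\tau^K\exp(-\kappa\tau^{1/25})\to0$.

*Step 1: the error.* Write $u_*=u_*^\xi$ and $\mathcal F(u)=(\partial_t-\Lambda)u-f(u)$. By Lemmas 6 and 8 and (F1),
$$\mathcal F(u_*)=\sum_j\big([\mathcal H,\eta]W+\eta f(W)-f(\eta W)\big)^{[j]}.$$
The function in parentheses is supported in $\{\rho\le d\le2\rho\}$ and is bounded in $X^0(e^{-\kappa d})$. So (F2) and (F3) give
$$\|\mathcal F(u_*)\|_{0,\mu^{-K}}=o(1).\tag{10}$$

*Step 2: an approximate inverse.* Let $\mathcal L=\partial_t-\Lambda-f'(u_*)$. Take $h\in X^0(\mu^{-K})$, write $\|h\|$ for its norm, and put
$$\psi(t)=\int_0^\infty e^{s(\Lambda-1)}h(t-s)\,ds.$$
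For large $S$ we have $(1-\Lambda)\mu^{-K}\ge\frac12\mu^{-K}$. The maximum principle and Schauder estimates give $\|\psi\|_{2,\mu^{-K}}\le C\|h\|$.

Since $f'(0)=-1$,
$$\mathcal L\psi=h-\sum_jg_j^{[j]},\qquad g_j=(1+f'(\eta W))\,\psi_j .$$
Each $g_j$ is supported in $\{d\le2\rho\}$. The decay of $W$ and (F2) give $\|g_j\|_{0,m_K}\le C\|h\|$. Define
$$\phi_j=\mathcal Tg_j,\qquad \mathcal Ph=\psi+\sum_j(\eta\phi_j)^{[j]}.$$
By Lemma 7 and (F2),
$$\|\mathcal Ph\|_{2,\mu^{1-K}}\le C\|h\|.\tag{11}$$
A direct computation gives
$$\mathcal L\mathcal Ph-h=\sum_j\Big((\eta-1)g_j+[\mathcal H,\eta]\phi_j+\eta\big(f'(W)-f'(\eta W)\big)\phi_j\Big)^{[j]}.$$
Each function in parentheses is supported in $\{\rho\le d\le2\rho\}$ and has norm at most $C\|h\|$ in $X^0(e^{-\kappa d})$. Hence
$$\|\mathcal L\mathcal Ph-h\|\le o(1)\|h\|.\tag{12}$$

*Step 3: the fixed point.* On the closed unit ball of $X^0(\mu^{-K})$, define
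$$\Phi_\xi(h)=h-\mathcal F(u_*+\mathcal Ph)=-\mathcal F(u_*)-(\mathcal L\mathcal Ph-h)+Q_{u_*}(\mathcal Ph).$$
Since $K\ge3$, we have $\mu^{2-2K}\le S^{-1}\mu^{-K}$. By (5) and (11), the last term has Lipschitz constant at most $C/S$.

Together with (10) and (12), this shows that $\Phi_\xi$ is a contraction of the ball for large $S$. Let $h^\xi$ be its fixed point. Then $u^\xi=u_*+\mathcal Ph^\xi$ solves (3), and (11) gives the stated estimate.

*Step 4: dependence on $\xi$.* We have $\pi_j^{\sigma\xi}(x,t)=\pi_{j+1}^\xi(x,t+1)$, and $\mu$ does not depend on time. Uniqueness of the fixed point gives the shift identity.

Suppose $\xi^i\to\xi$. Every subsequence of $h^{\xi^i}$ has a further subsequence converging locally uniformly to some $h$ in the unit ball. Along it, the functions $\psi$ converge locally uniformly. For each $j$, the functions $g_j$ then converge pointwise and are bounded in $X^0(m_K)$. Since $\mathcal T$ is tame, the $\phi_j$ converge too.

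The sums over $j$ are locally finite, uniformly in $i$. By the uniform Hölder bounds, $u^{\xi^i}\to u_*^\xi+\mathcal Ph$ in $C^{2,1}_{\rm loc}$, where $\mathcal P$ is formed with $\xi$. The limit solves (3), so $\Phi_\xi(h)=h$ and $h=h^\xi$. This proves continuity. ∎

## 6. Proofs of the main results

By Lemma 6 and Proposition 9, uniformly in space-time,
$$u^\xi=\sum_j(\eta V)^{[j]}+o(1).\tag{13}$$

**Range.** By (13), $-o(1)\le u^\xi\le U(0)+o(1)$. Compare $u^\xi$ with the solution of $\dot v=f(v)$ that starts from a small negative value at time $t_0$, and let $t_0\to-\infty$. This gives $u^\xi\ge0$. No time slice vanishes identically, so $u^\xi>0$ by the strong maximum principle.

**Persistent motion.** Given $t$, let $j=\lfloor t\rfloor$ and $x\in R(t-j)O(\xi_j)\Gamma$. Then $|x|\le R_*:=2r(0)$, and $\eta=1$ near $\pi_j(x,t)=(0,t-j)$. Therefore
$$\partial_tu^\xi(x,t)=(W_t-\dot R\,\partial_1W)(0,t-j)+o(1)=V_t(0,t-j)+o(1).$$
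This gives (c), with $c_*=\frac12\min_{0\le s\le1}|V_t(0,s)|>0$.

**Injectivity.** We use backward uniqueness [2]. A smooth bounded $w$ on $\mathbb R^n\times[t_0,0]$ with $|w_t-\Delta w|\le C(|w|+|\nabla w|)$ and $w(\cdot,0)=0$ vanishes identically. With forward uniqueness, it shows that $u^\xi(\cdot,0)=u^{\xi'}(\cdot,0)$ implies $u^\xi\equiv u^{\xi'}$.

Assume this identity and fix $j$. By (13), $u^\xi\ge V(0,0)-o(1)$ on the connected set
$$E_j=\{(x,t):\ t\le j,\ x\in R(t-j)O(\xi_j)\Gamma\}.$$
Let $\mathcal U_i'$ be the tubes of $\xi'$. Outside the disjoint open sets $\mathcal U_i'\cap\{t<i+1\}$, we have $u^{\xi'}\le V(0,1)+o(1)$.

Since $V(0,1)<V(0,0)$, the set $E_j$ lies in one of these open sets. Its index satisfies $i\ge j$. Divide by $r(t-j)$ and let $t\to-\infty$. As $\rho/r\to0$, inequality (9) yields $\xi_i'=\xi_j$.

By symmetry, $\xi_i'=\xi_l$ for some $l\ge i$. The entries of $\xi$ are distinct, so $l=i=j$. Thus $\xi=\xi'$.

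**Coding.** It remains to embed $(\Sigma_k,\sigma)$ in some $(\Xi_\delta,\sigma)$. Choose eight distinct points $q_0,\dots,q_7$ in $\{0,1,2\}+i\{0,1,2\}$. Expand $\nu\in\mathbb Z_2$ as $\sum_{l\ge0}\nu_l8^l$ with $0\le\nu_l\le7$, and put
$$q(\nu)=\sum_{l\ge0}4^{-l}q_{\nu_l},\qquad\text{so that}\quad |q(\nu)|<4 .$$
If $\nu$ and $\nu'$ first differ in digit $l$, comparing real or imaginary parts gives
$$|q(\nu)-q(\nu')|\ge4^{-l}\big(1-\tfrac23\big).$$
If moreover $\nu-\nu'$ is an ordinary integer, then $8^l$ divides it, so $4^{-l}\ge|\nu-\nu'|^{-2/3}$. Hence
$$\xi_j(\nu,s)=\frac{q(\nu+j)+9s_j}{13k}$$
defines a continuous injection $\Sigma_k\to\Xi_\delta$ with $\delta=1/(39k)$. It commutes with $\sigma$.

**Proof of Theorem 1.** Take $u_z=u^{\xi(z)}$ in Case I. ∎

**Proof of Theorem 3.** In Case II, take $u_z=e^{\gamma/2}u^{\xi(z)}$. It solves $u_t=\Delta u+F(x,u)$ with
$$F(x,u)=e^{\gamma/2}f(e^{-\gamma/2}u)-\big(\tfrac12\Delta\gamma+\tfrac14|\nabla\gamma|^2\big)u .$$
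This $F$ has the stated properties when $\beta$ is small. The factor $e^{\gamma/2}$ lies between a positive constant and $1$, so the bounds and (a)–(c) are preserved. ∎

**Proof of Corollary 2.** Take $\varepsilon<1-U(0)$. By (a) and (b), the set
$$\mathscr K=\{u_z(\cdot,s):\ z\in\Sigma_k,\ 0\le s\le1\}\subset\mathscr A$$
is compact and invariant. By (c), it contains no steady state. It contains every $\omega(u_z)$, and it carries an invariant measure by the Krylov–Bogolyubov theorem.

For $k=1$, the maps $\sigma^{2^lm}$ tend uniformly to the identity as $l\to\infty$, uniformly in $m\in\mathbb Z$. By (a) and (b), for each $L$,
$$\sup_{m\in\mathbb Z}\ \sup_{|x|\le L,\ t\in\mathbb R}|u_z(x,t+2^lm)-u_z(x,t)|\longrightarrow0 .$$
So $u_z$ is almost periodic.

Finally, for every $k$ the time-one map on $\mathscr A$ has a compact subsystem conjugate to $(\Sigma_k,\sigma)$. Its entropy is therefore at least $\log k$ for every $k$. ∎

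## 7. Almost periodic cannot be improved to periodic

**Proposition 10.** Let $F$ be uniformly smooth and let $N$ be arbitrary. Every bounded time-periodic solution of $u_t=\Delta u+F(x,u)$ on $\mathbb R^N$ is stationary.

*Proof.* Let $T$ be the period, $\bar u$ the time average, and $v=u-\bar u$. All derivatives of $u$ are bounded. For $0<\epsilon\le1$ put $\zeta=e^{-\epsilon\langle x\rangle}$ and $\|g\|^2=\int_0^T\!\!\int\zeta|g|^2$.

Multiply the equation by $\zeta v$ and integrate. Since $v$ has time average zero,
$$\|\nabla v\|^2=-\iint v\,\nabla\zeta\cdot\nabla v+\iint\zeta v\,\big(F(x,u)-F(x,\bar u)\big).$$
Thus $\|\nabla v\|\le C\|v\|\le CT\|u_t\|$, with $C$ independent of $\epsilon$.

Multiplying instead by $\zeta u_t$ gives
$$\|u_t\|^2=-\iint u_t\,\nabla\zeta\cdot\nabla v\le\epsilon CT\|u_t\|^2 .$$
For small $\epsilon$ this forces $u_t=0$. ∎
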